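\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\im}{\bm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sli}{\mathbf{d}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\Sat}{\mathscr{S}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\rel}{\mathcal{U}}
\newcommand{\mom}{\mathsf{m}}
\newcommand{\dif}{\,\mathrm{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
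\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title{H-principle for classical solutions of the Muskat problem with viscosity jump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Convex integration turns subsolutions of the 2D IPM system into weak solutions which have no interface at all. We show that the same flexibility is already present among classical solutions. For every Atwood number $|A|<1$ and every bounded time interval, each continuous strict subsolution on the torus is a weak* limit of exact solutions of the Muskat problem, without forcing or surface tension, made of finitely many strictly convex $C^k$ bubbles. As a consequence, $L^1$-small perturbations of the unstable flat interface produce Otto's profile at every admissible speed, and mixing solutions obtained by convex integration from these profiles are strong limits of classical solutions. The proof rests on a subelliptic estimate at the points where the Rayleigh-Taylor function of a convex bubble changes sign.
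\end{abstract}

\maketitle

\section{Introduction and main results}

Two incompressible fluids of different densities and viscosities fill a 2D porous medium and move under gravity. Let $\theta=1$ in the heavier fluid and $\theta=-1$ in the lighter one, and let $u$ be the velocity. We identify $\R^2$ with $\mathbb{C}$ and write $\im=(0,1)$. After normalization, mass conservation, incompressibility and Darcy's law give the \textbf{IPM system}
\begin{equation}\label{IPM}\tag{$\mathrm{IPM}_A$}
\partial_t\theta+\nabla\cdot(\theta u)=0,\qquad
\nabla\cdot u=0,\qquad
\nabla^\perp\cdot(u+A\theta u+\theta\im)=0,
\end{equation}
where $A\in(-1,1)$ is the Atwood number of the viscosities. We work on $\T^2=\R^2/\Z^2$ with the normalization $\int u\dif x=0$, as in \cite[\S3]{Men}.

The \textbf{Muskat problem} asks for classical solutions, in which a regular interface separates the fluids. It is locally well-posed under the Rayleigh-Taylor (RT) condition \cite{CCG}. Without this condition it is ill-posed \cite{SCH}, although analytic interfaces can be evolved for a short time \cite{CCFGL}.

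In the unstable regime one therefore looks for a macroscopic description. Replacing $\theta u$ by a new unknown $m$ gives a linear system for $z=(\theta,u,m)$,
\begin{equation}\label{lin}\tag{$\mathbf{T}_A$}
\partial_t\theta+\nabla\cdot m=0,\qquad
\nabla\cdot u=0,\qquad
\nabla^\perp\cdot(u+Am+\theta\im)=0,\qquad \textstyle\int u\dif x=0.
\end{equation}
A \textbf{subsolution} is a solution of \eqref{lin} with values in the closure of the set $\rel_A$ defined by $|\theta|<1$ and
\begin{equation}\label{rel}
|2(1-\theta A)(m-\theta u)+(1-\theta^2)(Au+\im)|<(1-\theta^2)|Au+\im|.
\end{equation}
After the non-uniqueness result of \cite{CFG}, this set was found by Sz\'ekelyhidi \cite{Sze} for $A=0$ and by Mengual \cite{Men} for $|A|<1$. Their h-principles attach infinitely many weak solutions to a subsolution. They have been applied to curved interfaces in \cite{CCF,FS,CFM,CFGe} for $A=0$, and by Luna-Velasco and Mengual \cite{LM} for $A\neq0$.

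In all these weak solutions both fluids are present in every open subset of the mixing zone. This leaves open whether subsolutions have anything to do with the motion of actual interfaces. Classical solutions are rigid objects, and one might hope that being a limit of them singles out a few subsolutions, such as Otto's \cite{Otto}. This would give a selection criterion of the kind sought in \cite{Men,CFGe}. A closely related question is raised in \cite[\S1]{LM}: whether a suitable subsolution describes the average of the flows issued from vanishingly small perturbations of the datum.

\medskip
\textbf{The main results.} We prove that classical solutions satisfy the h-principle too. We call a subsolution \textbf{strict} if it is continuous on $[0,T]\times\T^2$ with values in $\rel_A$ (cf.~Def.~\ref{def}).

\begin{thm}[H-principle for classical solutions]\label{HP}
Let $|A|<1$, $T>0$ and $k\geq3$, and let $\breve z$ be a strict subsolution on $[0,T]\times\T^2$. Then there is a sequence of classical solutions $(\theta_l,u_l)$ to \eqref{IPM}, of class $C^k$ on the whole interval $[0,T]$, such that:
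\begin{enumerate}[(a)]
\item at each time the heavier fluid consists of finitely many strictly convex bubbles with disjoint closures;
\item $\sup_l\|u_l\|_{L^\infty}<\infty$ and $(\theta_l,u_l,\theta_lu_l)\to\breve z$ in $C([0,T];L^\infty_{w*}(\T^2))$.
\end{enumerate}
\end{thm}

There is no smallness, analyticity or stability assumption, and the volume fraction of the bubbles may take any value in $(0,1)$.

Our first application concerns the flat datum $\theta_0=\operatorname{sgn}x_2$, $|x_2|<\frac12$, whose interface $x_2=0$ is unstable. Otto's profile is
\[
\Theta_A(t,x)=\frac{x_2+At}{t+Ax_2+\sqrt{(1-A^2)t(t+Ax_2)}}
\quad\text{for}\quad -\frac{2t}{1+A}<x_2<\frac{2t}{1-A},
\]
and $\Theta_A=\theta_0$ elsewhere. Let $T\leq(1-|A|)/4$, so that this strip fits in the torus. For each speed $0<c\leq1$,
\begin{equation}\label{zc}
\breve\theta_c(t)=\Theta_A(ct),\qquad \breve u_c=0,\qquad
\breve m_c=-c\,\frac{1-\breve\theta_c^2}{1-A\breve\theta_c}\,\im
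\end{equation}
is a subsolution $\breve z_c$. For $c<1$ it takes values in $\rel_A$ on its mixing zone $\{|\breve\theta_c|<1\}$, see \cite[\S2]{Men}.

\begin{thm}\label{flat}
For every $0<c\leq1$ there are classical solutions on $[0,T]$ whose initial phases converge to $\theta_0$ strongly in $L^1$ and which converge to $\breve z_c$ in $C([0,T];L^2_w)$. The same holds for any other subsolution with zero velocity starting from $\theta_0$.
\end{thm}

Thus approximation by classical solutions selects neither the speed nor the profile. It does not exclude mixing solutions either. For $c<1$, let $\mathscr X_0$ be the set of subsolutions which take values in $\rel_A$ on the mixing zone of $\breve z_c$ and differ from $\breve z_c$ by a smooth function compactly supported there. Convex integration constructs mixing solutions as limits of such perturbations.

\begin{thm}\label{wild}
Let $(\theta,u)$ be a weak solution with $|\theta(t)|=1$ a.e.\ for every $t$, such that $(\theta,u,\theta u)$ is a limit of elements of $\mathscr X_0$ in $C([0,T];L^2_w)$. Then $(\theta,u)$ is a limit of classical solutions in the norm of $C([0,T];L^2)$.
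\end{thm}

For $A=0$ we also reach all piecewise continuous subsolutions, with curved mixing zones and regions of pure fluid (cf.~Thm.~\ref{closure}).

Let us say what is not proved. We do not know whether every merely measurable subsolution is a classical limit. Our initial data are carefully prepared, and they are close to $\theta_0$ in $L^1$ but not as interfaces. Hence nothing is claimed about random perturbations. The limit of vanishing surface tension is not treated.

\subsection{Why a bubble can be steered}
We describe the idea informally. The solutions consist of about $\eps^{-2}$ bubbles of size $\eps$. They form a slowly deforming array of the inclusions found by Vigdergauz in the theory of composites \cite{Vig}. Without deformation such an array travels rigidly, like the Taylor-Saffman ellipses \cite{TS} and the Hele-Shaw arrays of \cite{SV} (see also \cite{Trav} for traveling Muskat bubbles). As the shape of the inclusion varies, the averaged states fill exactly $\rel_A$ (cf.~Lemmas~\ref{disc} and~\ref{cell}).

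Each bubble has an unstable half, and its natural time scale is $\eps$. It must nevertheless follow a prescribed path for a time of order one. For this reason we do not solve a Cauchy problem. We regard the contour equation as an underdetermined equation in space-time.

On a convex bubble, the linearized flow carries perturbations from the unstable half to the stable one. This is the good sign in H\"ormander's bracket condition \cite{Hor}, and it gives solvability at high frequencies. For an ellipse the remaining frequencies are handled by a triangular structure on harmonic polynomials; a structure of this type was used for the circle in \cite{GGPS}. In a dense array we have no such structure. We recover it by placing around each bubble a ring of much smaller elliptic bubbles, the \emph{satellites}. They are invisible in the limit and serve as controls, in the spirit of Coron's return method \cite{Cor}. All these mechanisms degenerate when the bubble velocity $V$ satisfies $AV+\im=0$, which is the pinch singularity of \cite{Men}.

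\medskip
\textbf{Organization of the paper.} In Section~\ref{sec:limits} we rewrite the relaxation and deduce Theorems~\ref{flat} and~\ref{wild} from Theorem~\ref{HP}. Section~\ref{sec:proof} reduces Theorem~\ref{HP} to three properties (H1)-(H3) and checks (H3). The approximate solutions of (H1) are built in Section~\ref{sec:approx}, and the linear estimate (H2) is proved in Section~\ref{sec:linear}.

\section{Classical limits of $(\mathrm{IPM}_A)$}\label{sec:limits}

\begin{defi}\label{def}
A \textbf{subsolution} is a distributional solution $z\in C([0,T];L^2_w(\T^2))$ of \eqref{lin} such that, at each time, $|\theta|\leq1$ and \eqref{rel} holds a.e.\ with ``$\leq$''. If $m=\theta u$, then $(\theta,u)$ is a \textbf{weak solution}.

A weak solution is \textbf{classical of class $C^k$} if $\theta=2\cdot\one_{D(t)}-1$, where $\partial D(t)$ consists of finitely many disjoint simple closed curves with regular parametrizations that are $C^k$ in space and time, and $u$ is $C^1$ up to the interface on both sides.
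\end{defi}

Testing Darcy's law with $u$ gives $(1-|A|)\|u\|_2\leq1$ for weak solutions. They therefore lie in a metrizable subset of $C([0,T];L^2_w)$. We fix $k\geq3$ and denote by $\CC_A$ the closure of the set of classical triples $(\theta,u,\theta u)$ in this space.

It is convenient to use the variables of the heavier phase. Set
\[
\alpha=-\frac{2A}{1+A}>-1,\qquad \beta=\frac{2}{1+A},\qquad b=u+Am+\theta\im,
\]
\[
s=\frac{1+\theta}{2},\qquad J=\frac{u+m}{2},\qquad V=\frac Js,\qquad
E=\beta\im-\alpha V,\qquad W=\frac{b-\im}{1+A}.
\]
Here $V$ is the mean velocity of the heavier fluid, and $W$ is the velocity that Darcy's law assigns to it. We also use the lower semicontinuous convex function
\[
\mathcal D(z)=(1+A)\frac{|J|^2}{s}+(1-A)\frac{|u-J|^2}{1-s}+m_2 ,
\]
with the convention $0/0=0$.

\begin{lemma}\label{disc}
Let $|\theta|<1$. The following are equivalent:
\begin{enumerate}[(a)]
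\item $z\in\rel_A$.
\item $\mathcal D(z)<u\cdot b$.
\item $E\neq0$ and $V-W=(1-s)ME$ for a positive definite symmetric matrix $M$ with trace one.
\end{enumerate}
The matrix $M$ is a smooth function of $z\in\rel_A$. For $|\theta|\le1$, the non-strict versions of (a) and (b) are equivalent too.
\end{lemma}

\begin{proof}
Let $\sli=V-\frac{u-J}{1-s}$, so that $m-\theta u=\frac12(1-\theta^2)\sli$ and $u=V-(1-s)\sli$. Squaring \eqref{rel} gives $\sli\cdot((1-\theta A)\sli+2(Au+\im))<0$. The second factor equals $(1+A)(E+(1+\alpha)\sli)$. Direct computation also gives
\[
\mathcal D(z)-u\cdot b=(1+A)s(1-s)\,\sli\cdot(E+(1+\alpha)\sli),\qquad
V-W=(1-s)(E+(1+\alpha)\sli).
\]
Hence (a) and (b) both mean $|E+2(1+\alpha)\sli|<|E|$. A symmetric matrix with trace one has the form $2Mv=v+\lambda v^*$, where $\lambda\in\mathbb C$ and $*$ is complex conjugation. It is positive definite if and only if $|\lambda|<1$. The identity in (c) says $\lambda E^*=E+2(1+\alpha)\sli$, which proves the equivalence. If $|\theta|=1$, both non-strict conditions reduce to $m=\theta u$.
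\end{proof}

\begin{thm}\label{closure}
Let $|A|<1$.
\begin{enumerate}[(a)]
\item Every element of $\CC_A$ is a subsolution.
\item Every subsolution with $u=0$ belongs to $\CC_A$.
\item For $A=0$, so does every bounded subsolution that is continuous on $(0,T]\times\T^2$ except for jumps across finitely many disjoint closed curves, of class $C^1$ in space and time, with continuous traces.
\item Let $\breve z$ be as in (b) or (c), and continuous on an open set $\Omega\subset(0,T]\times\T^2$. Let $z'\in C_c(\Omega)$ solve \eqref{lin}, with $\breve z+z'\in\rel_A$ on $\Omega$. Then $\breve z+z'\in\CC_A$.
\item If classical solutions converge to $z$ in $C([0,T];L^2_w)$ and $|\theta(t)|=1$ a.e.\ for every $t$, then they converge in $C([0,T];L^2)$.
\end{enumerate}
\end{thm}

Part (a) is the known direction (cf.~\cite{Sze,LM}), and we include it for completeness.

\begin{proof}[Proof, assuming Theorem~\ref{HP}]
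(a) Classical solutions satisfy $\mathcal D(z)=u\cdot b$. At each fixed time the right-hand side passes to the limit by the div-curl lemma, and $\mathcal D$ is convex.

(b) The constant state $z_*=(0,0,-\im/2)$ has $\mathcal D(z_*)<0$. Let $\rho_\delta$ be a mollifier in $x$. By convexity, $(1-\delta)\breve z*\rho_\delta+\delta z_*$ is a strict subsolution, and it tends to $\breve z$ as $\delta\to0$.

(c) For $0<\lambda<1$ put
\[
z^\lambda(t)=\big(\lambda\breve\theta,\ \lambda\breve u,\ \lambda^2\breve m-\tfrac12(1-\lambda^2)\im\big)(\lambda t+(1-\lambda)T).
\]
This solves $(\mathbf T_0)$ and tends to $\breve z$ as $\lambda\to1$. The left-hand side of \eqref{rel} is at most $\lambda^2(1-\breve\theta^2)$, while the right-hand side is $1-\lambda^2\breve\theta^2$. So $z^\lambda$ takes values in a compact subset of $\rel_0$. The jumps of $u^\lambda$ are tangential and those of $b^\lambda$ are normal. Therefore
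\[
(u^\lambda\cdot b^\lambda)*\rho_\delta-(u^\lambda*\rho_\delta)\cdot(b^\lambda*\rho_\delta)\to0
\quad\text{uniformly as }\delta\to0.
\]
By Jensen's inequality and Lemma~\ref{disc}, $z^\lambda*\rho_\delta$ is strict for small $\delta$.

(d) The strict approximations just constructed converge to $\breve z$ uniformly on the support of $z'$. They therefore remain strict after adding $z'$.

(e) Since $\|\theta(t)\|_2$ is constant, $\{\theta(t)\}$ is compact in $L^2$. Hence $\|\theta_l-\theta\|_2^2=2\int\theta(\theta-\theta_l)\to0$ uniformly in $t$. By (a), $m=\theta u$. Subtracting the two Darcy laws gives $(1-|A|)\|u_l-u\|_2\leq\|(\theta_l-\theta)(Au+\im)\|_2$. The same bound between two different times shows that $u\in C([0,T];L^2)$. So the right-hand side tends to zero uniformly.
\end{proof}

Theorem~\ref{flat} follows from (b), because weak convergence to $\theta_0$ of functions with values $\pm1$ is strong. Theorem~\ref{wild} follows from (d) and (e).

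\section{Proof of the h-principle}\label{sec:proof}

We may assume that $\breve z$ is smooth and strict on $I\times\T^2$, where $I=[-t_0,T+t_0]$ and $0<t_0<1$. Indeed, first mollify in $x$. Then extend $m$ constantly in time, mollify it in $t$, and recover $\theta$ and $u$ from \eqref{lin} and $\theta(0)$. The result is uniformly close to $\breve z$ on $[0,T]$, and a diagonal argument concludes. From now on $s,V,E,M$ denote the smooth fields attached to $\breve z$ by Lemma~\ref{disc}, and $\breve W$ denotes its field $W$.

\subsection{The contour equation}
Let $G$ be the Green function of $\T^2$, so that $\Delta G=\delta_0-1$. The orthogonal projection onto curl-free fields is $\Q v=\nabla G*(\nabla\cdot v)+\int v$. The last three equations of \eqref{lin} are equivalent to the first identity below, and they imply the second:
\begin{equation}\label{uW}
(1-A)u=-2(\mathrm{Id}-\Q)(AJ+s\im),\qquad W=\Q(\beta s\im-\alpha J)-\beta\im .
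\end{equation}

Consider a finite union $D(t)$ of bubbles $D_j(t)=c_j(t)+r_jB_j(t)$ with disjoint closures. We parametrize $\partial B_j$ and $\partial D_j$ by
\[
\zeta_j=\sqrt{2R_j(t,\omega)}\,e^{\im\omega},\qquad Z_j=c_j+r_j\zeta_j,\qquad \omega\in\Sp=\R/2\pi\Z .
\]
We always assume that the areas $|B_j|=\int R_j\dif\omega$ do not depend on $t$. Lifting each bubble continuously to $\R^2$, define
\begin{equation}\label{YW}
\PP=\alpha\partial_t+\beta\partial_{x_2},\qquad
Y=\nabla G*\one_D-\sum_j\int_{D_j}x\dif x,\qquad
W=\PP Y-\beta(1-|D|)\im .
\end{equation}
Inside each bubble $W$ is the gradient of a harmonic function. Traces on $\partial D$ are taken from inside unless they are marked ``out''. Writing $v\wedge w=v_1w_2-v_2w_1$, set
\[
\FF_j(R)=(\partial_tZ_j-W(Z_j))\wedge\partial_\omega\zeta_j
=r_j\partial_tR_j-(W(Z_j)-\dot c_j)\wedge\partial_\omega\zeta_j .
\]
Each $\FF_j$ has zero mean in $\omega$.

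\begin{lemma}\label{contour}
If $R\in C^k$ with $k\ge4$ and $\FF(R)=0$ on $[0,T]$, then $D$ is the heavier phase of a classical solution. Moreover $u=W$ in $D$, and $\|u\|_\infty\leq C_A(1+\|W\|_{L^\infty(D)})$.
\end{lemma}

\begin{proof}
Put $J=\one_DW$. Since $\partial D$ moves with $W$, we have $\partial_t\one_D+\nabla\cdot J=0$ and $\Q J=-\partial_tY$. Define $u$ by \eqref{uW} with $\one_D$ in place of $s$, and let $m=2J-u$. Then \eqref{lin} holds, and the fields $W$ in \eqref{uW} and \eqref{YW} agree. In $D$ the definition of $W$ reads $(1+A)W=(1-A)u+2AW$. So $u=W$ there, and $m=\theta u$ everywhere. Outside $D$ the field $u$ is harmonic. Its boundary values are bounded because the normal part of $u$ and the tangential part of $b$ are continuous.
\end{proof}

Let $\mathsf Y_j=Y(t,Z_j)$. By the chain rule,
\begin{equation}\label{chain}
(\PP Y)(Z_j)=\alpha\partial_t\mathsf Y_j+\nabla Y(Z_j)\,(\beta\im-\alpha\partial_tZ_j).
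\end{equation}
In $D$ the matrix $\nabla Y$ has trace $1-|D|$. Since $Hv\wedge w+v\wedge Hw=(\operatorname{tr}H)\,v\wedge w$ for any matrix $H$, we get
\begin{equation}\label{quad}
r_j\FF_j=\big((1+\alpha(1-|D|))\partial_tZ_j-\alpha\partial_t\mathsf Y_j\big)\wedge\partial_\omega Z_j
+(\beta\im-\alpha\partial_tZ_j)\wedge\partial_\omega\mathsf Y_j .
\end{equation}
With the number $|D|$ frozen, the right-hand side defines an operator $\mathsf F(Z)$ on families of parametrized curves. It is local in $t$ and commutes with translations in $(t,\omega)$.

\subsection{Three properties}
Let $1/\eps$ be a large integer. For a family $f=(f_j)$ we write $f=O(\lambda)$ if every derivative of $f_j$ in $(t,\omega)$, including $f_j$ itself, is bounded by a constant times $\lambda$. The constant may depend on the order of the derivative, but not on $j$ or $\eps$. Sobolev norms of families are summed in $\ell^2$ over $j$. ``Zero mean'' always refers to the variable $\omega$.

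In Section~\ref{sec:approx} we construct a reference family $(c_j,r_j,R_j^0)$ on $I$ with the following features. It has at most $C\eps^{-2}$ bubbles, at mutual distance at least $\eps/C$. Each $r_j$ is $\eps$ or $\eps^2$, and $\dot c_j,R^0_j=O(1)$. The shapes $B_j^0$ range in a compact family of smooth domains with positive curvature. Finally,
\begin{equation}\label{weakconv}
\one_D\to s,\qquad \sum_j\one_{D_j}\dot c_j\to sV\qquad\text{in }C(I;L^\infty_{w*}),
\end{equation}
and $\max_j|\dot c_j|\le\|V\|_\infty+o(1)$.

We keep $c_j$ and $r_j$ fixed, and we fix a large integer $k_0$. A family $R$ is \textbf{admissible} if each $R_j-R_j^0$ has zero mean and $\|R_j-R^0_j\|_{C^{k_0}(I\times\Sp)}\leq\eps^{1/10}$. Admissible bubbles are strictly convex and disjoint, and they satisfy \eqref{weakconv}. The following holds for small $\eps$.

\medskip
\textbf{(H1) Approximate solutions.} For every $N$ and $\eps\le\eps_0(N)$ there is an admissible $R^N=R^0+O(\eps^{1/5})$ with $\FF(R^N)=O(\eps^N)$. Moreover, $\sup_j\|W-\dot c_j\|_{L^\infty(D_j)}\to0$ as $\eps\to0$, uniformly in $t$ and in admissible $R$.

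\medskip
\textbf{(H2) Solvability.} Let $R$ be admissible, and let $L=D\FF(R)$ act on families with zero mean. Then its $L^2$ adjoint satisfies
\[
\|g\|_{H^{1/2}(\R\times\Sp)}\leq\eps^{-C}\|L^*g\|_{L^2}
\]
for all smooth $g$ with zero mean and compact support in the interior of $I\times\Sp$.

\medskip
\textbf{(H3) Loss of one derivative.} For admissible $R$, $l\geq1$ and $0\leq\sigma\leq1$,
\[
\|D^l\mathsf F(Z)[h_1,\dots,h_l]\|_{H^{\sigma-1}}\leq\eps^{-C_l}\|h_1\|_{H^\sigma}\prod_{i\geq2}\|h_i\|_{C^{k_0}},
\]
where all norms are taken in $(t,\omega)$.

\begin{proof}[Proof of (H3)]
By Green's formula, $\mathsf Y_j$ is the complex conjugate of
\begin{equation}\label{cauchy}
\frac{\im}{4\pi}\int_{\Sp}\frac{(Z_j(\omega)-Z_j(\omega'))^*}{Z_j(\omega)-Z_j(\omega')}\,\partial_\omega Z_j(\omega')\dif\omega' ,
\end{equation}
plus contour integrals with smooth kernels, whose derivatives are bounded by powers of $1/\eps$. Let $[h]=(h(\omega)-h(\omega'))/(e^{\im\omega}-e^{\im\omega'})$. The quotient in \eqref{cauchy} equals $-e^{-\im(\omega+\omega')}[Z_j]^*/[Z_j]$, and $|[Z_j]|\geq r_j/C$.

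Hence the $l$-th derivative of \eqref{cauchy} is a sum of terms $\int K[h_1]\dif\omega'$, $\int K[h_1]^*\dif\omega'$ and $\int K\partial_\omega h_1\dif\omega'$. The kernels $K(t,\omega,\omega')$ are bounded in $C^3$ by $\eps^{-C_l}\prod_{i\ge2}\|h_i\|_{C^{k_0}}$. In the first two terms we freeze $K$ at $\omega'=\omega$. This leaves a multiple of a bounded Fourier multiplier, a multiplication operator, and an operator with $C^2$ kernel. In the last term we integrate by parts. So $h_1\mapsto D^l\mathsf Y[h_1,\dots,h_l]$ is bounded on $L^2$ and on $H^1$. Now use \eqref{quad} and interpolate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{HP}]
\textit{Step 1. A periodic problem.} Embed $I$ in the circle $\R/(T+2)\Z$. In this proof $H^\sigma$ denotes families with zero mean on the product of this circle with $\Sp$. Take a cutoff $\chi(t)$ supported in the interior of $I$ and equal to $1$ on $[0,T]$. For $v=(f,w)$ set
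\[
\GG(v)=\chi\,\FF(R^N+f)+(1-\chi)(1-\Delta_{t,\omega})^{1/2}w .
\]
Fix a multiple $q$ of $4$ with $q\geq2(k+k_0)+8$. If $\|v\|_{H^q}\leq\eps$, then $R^N+f$ is admissible and of class $C^{k+1}$. It suffices to find such a $v$ with $\GG(v)=0$. Indeed, Lemma~\ref{contour} then gives a classical solution on $[0,T]$. By (H1) and \eqref{weakconv}, its velocity is bounded and $(\one_D,\one_DW)\to(s,sV)$. The convergence of $u$ and $m$ follows from \eqref{uW}.

Below, $C_0$ is an exponent independent of $N$, and $\eps$ is small depending on $N$. Writing $g=\chi g+(1-\chi)g$, we deduce from (H2) that $\|g\|_{H^{1/2}}\leq\eps^{-C_0}\|D\GG(v)^*g\|_{L^2}$ for smooth $g$. By the Hahn-Banach theorem,
\begin{equation}\label{solve}
D\GG(v)h'=y\quad\text{has a solution with}\quad\|h'\|_{L^2}\leq\eps^{-C_0}\|y\|_{H^{-1/2}} .
\end{equation}

\textit{Step 2. Quasilinearization.} For $\lambda\geq1$ let $\JJ=1+\lambda^{-q}(\partial_t^q+\partial_\omega^q)$ and $h=\JJ v$. Then $\|v\|_{H^\sigma}\leq C\lambda^\sigma\|h\|_{L^2}$ for $0\le\sigma\leq q$. Define
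\[
\mathcal R(v)=\JJ\GG(v)-D\GG(v)\JJ v .
\]
The operator $\GG$ is a translation invariant function of $v$ and of the smooth data $R^N,c_j,e^{\im\omega},\chi$. Expand $\partial_t^q\GG(v)$ and $\partial_\omega^q\GG(v)$ by the chain rule. The terms with $q$ derivatives on $v$ cancel in $\mathcal R$. Every other term is multilinear in derivatives of the data and in derivatives of $v$ of order at most $q-1$. At most one factor carries more than $q/2$ derivatives of $v$, so the others are controlled in $C^{k_0}$.

By (H3) with $\sigma=1$, the map $\mathcal R:H^q\to L^2$ has second derivative bounded by $\eps^{-C}$ on $\{\|v\|_{H^q}\leq\eps\}$. Its derivative at zero is $[\JJ,D\GG(0)]$. By (H3) with $\sigma=\frac12$, this commutator maps $H^{q-1/2}$ to $H^{-1/2}$ with norm at most $\eps^{-C}\lambda^{-q}$. Therefore
\begin{equation}\label{Rest}
\|\mathcal R(v)\|_{H^{-1/2}}\leq\eps^{-C_0}\big(\eps^N+\lambda^{-1/2}\|h\|_{L^2}+\lambda^{2q}\|h\|_{L^2}^2\big).
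\end{equation}

\textit{Step 3. Fixed point.} Take $\lambda=\eps^{-4C_0-2}$, and let $\mathcal O$ be the closed ball of radius $\eps^{N/2}$ in $L^2$. Let $N$ be large in terms of $C_0$ and $q$. Then every $h\in\mathcal O$ gives $\|v\|_{H^q}\leq\eps$. By \eqref{solve} and \eqref{Rest}, the convex set
\[
\Xi(h)=\{h'\in\mathcal O:\ D\GG(v)h'=-\mathcal R(v)\}
\]
is non-empty. Its defining equation reads $\langle h'-h,D\GG(v)^*g\rangle=-\langle\GG(v),\JJ g\rangle$ for all smooth $g$. Weak convergence of $h$ implies strong convergence of $v$ in $H^{q-1}$, so the graph of $\Xi$ is weakly closed.

We apply the Kakutani-Fan theorem \cite{Fan}: a set-valued self-map of a compact convex set in a locally convex space, with closed graph and non-empty convex values, has a fixed point. We obtain $h\in\Xi(h)$. This means $\JJ\GG(v)=0$, and so $\GG(v)=0$.
\end{proof}

\section{The approximate solutions}\label{sec:approx}

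\subsection{The periodic cell}
The inclusions below are those of Vigdergauz \cite{Vig}. Their construction by an obstacle problem is due to Liu, James and Leo \cite{LJL}. We give a proof because we need positive curvature and smooth dependence on the parameters.

\begin{lemma}\label{cell}
Let $\Lambda\subset\R^2$ be a lattice, $0<s<1$, and $M$ a positive definite symmetric matrix with trace one. There are a smooth convex domain $B=-B$ with positive curvature and a $\Lambda$-periodic $\Phi\in C^{1,1}$ such that the sets $\bar B+\lambda$, $\lambda\in\Lambda$, are disjoint and
\[
\Delta\Phi=\one_{B+\Lambda}-s,\qquad \nabla^2\Phi=(1-s)M\ \text{ in }B .
\]
Outside $\bar B+\Lambda$, the matrix $(1-s)M-\nabla^2\Phi$ is positive definite with trace one. The domain $B$ depends smoothly on $(\Lambda,s,M)$.
\end{lemma}

\begin{proof}
\textit{Step 1. Existence.} Let $q(\xi)=\frac{1-s}{2}\xi\cdot M\xi$ and $\psi=\min_{\lambda\in\Lambda}q(\cdot-\lambda)$. Let $\Phi\geq0$ be the largest upper semicontinuous periodic function with $\Phi\leq\psi$ and $\Delta\Phi\geq-s$. Since $\psi-q$ is concave, $\frac12(\Phi(\cdot+h)+\Phi(\cdot-h))-q(h)$ is a competitor for every $h$. Hence $w=q-\Phi\geq0$ is convex. As $\Delta w\leq1$, it is $C^{1,1}$.

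Let $\bar B=\{w=0\}$, a symmetric compact convex set. The contact set $\{\Phi=\psi\}$ is $\bar B+\Lambda$, and $\Delta\Phi=-s$ off this set by maximality. At a common point of $\bar B$ and $\bar B+\lambda$ the gradients of $q$ and $q(\cdot-\lambda)$ agree, which forces $\lambda=0$. Thus $\Delta\Phi=\one_{\bar B+\Lambda}-s$, and $\bar B$ has volume fraction $s>0$.

Near $\bar B$ we have $\Delta w=\one_{\{w>0\}}$. For this obstacle problem, the free boundary is analytic near any point where the contact set has positive density \cite{Caf,KN}. By convexity this holds at every point of $\partial B$.

\textit{Step 2. Curvature.} The outer trace of $\nabla^2w$ on $\partial B$ is $\nu\otimes\nu$, where $\nu$ is the outer unit normal. So $H=w_{11}-w_{22}-2\im w_{12}$ is periodic and holomorphic outside $\bar B+\Lambda$, and it equals $(\nu^*)^2$ on the boundary. By the maximum principle $|H|<1$ outside. Since $\Delta w=1$ there, this says that $\nabla^2w>0$. By Hopf's lemma, $\partial_\nu\log|H|\neq0$ on $\partial B$. Hence the tangential derivative of $\arg H=-2\arg\nu$ does not vanish, and the curvature is positive.

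\textit{Step 3. Smooth dependence.} Let $R\in H^l(\Sp)$, with $l$ large, be $\pi$-periodic and describe a nearby domain $B_R$ of volume fraction $s$. Let $\Phi_R$ be the periodic solution of $\Delta\Phi_R=\one_{B_R+\Lambda}-s$. By \eqref{cauchy}, $\partial_1(\Phi_R-q)(\zeta)$ is a smooth function of $R$ and the parameters, with values in the $\pi$-antiperiodic part of $H^l$.

At $B$, its derivative in $R$ sends $f$ to the inner trace of $\partial_1\varphi$, where $\varphi$ is the periodic single layer potential of $f\dif\omega$. This is an isomorphism on $\pi$-periodic $f$ with zero mean. Indeed, an odd harmonic function in $B$ has an even harmonic $\partial_1$-primitive, unique up to a constant. Moreover, the single layer operator is an isomorphism from densities in $H^l$ with zero mean onto $H^{l+1}/\R$.

For nearby parameters, the implicit function theorem gives a smooth family of domains with $\Phi_R=q$ in $B_R$, after adding a constant. The maximum principle of Step 2 shows that $q-\Phi_R$ is convex, hence non-negative. So $\Phi_R\leq\psi$, with equality on $B_R+\Lambda$. By comparison, $\Phi_R$ is the maximal function of Step 1.
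\end{proof}

\subsection{The reference family}
Let $X(t,y)$ be the flow of $V$ with $X(0,y)=y$. Apply Lemma~\ref{cell} to the lattice $\nabla X(t,y)\Z^2$ and to the values of $s$ and $M$ at $(t,X(t,y))$. This gives $B(t,y)$ and $\Phi(t,y;\cdot)$. Since $\partial_ts+\nabla\cdot(sV)=0$, the area $|B(t,y)|=s(0,y)$ is constant in time. By compactness there is $\delta>0$ such that the lattice translates of $(1+4\delta)\bar B$ are always disjoint.

The \textbf{large bubbles} are indexed by $j\in\BB=(\Z/\eps^{-1}\Z)^2$. They are given by
\[
c_j=X(t,\eps j),\qquad r_j=\eps,\qquad B_j^0=B(t,\eps j),\qquad \Phi_j=\Phi(t,\eps j;\cdot).
\]
We attach to them the neighborhoods and annuli
\[
\Omega_j=c_j+\eps(1+3\delta)B_j^0,\qquad
\mathcal A_j=c_j+\eps\big((1+2\delta)B_j^0\setminus(1+\tfrac\delta2)\bar B_j^0\big).
\]
For small $\eps$, the sets $\Omega_j$ are at mutual distance at least $\eps/C$.

Fix an integer $n$, to be chosen in Section~\ref{sec:linear}. Each $j\in\BB$ carries $n$ \textbf{satellites} $i$, one for each point $\xi_i=(1+\delta)\zeta_j^0(t,\omega_i)$ with $\omega_i\in\frac{2\pi}{n}\Z$. They are given by
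\[
c_i=c_j+\eps\xi_i,\qquad r_i=\eps^2,\qquad B_i^0=(\det M_i)^{1/2}M_i^{-1}\{|\xi|<1\},
\]
where $M_i=((1-s)M)(t,c_j)-\nabla^2\Phi_j(\xi_i)$. By Lemma~\ref{cell}, $M_i$ is positive definite with trace one. So $B_i^0$ is an ellipse of area $\pi$, and its logarithmic potential has Hessian $M_i$ inside. We write $\Sat$ for the set of all satellites.

The total area of the satellites tends to zero, so \eqref{weakconv} is the convergence of Riemann sums. For every bubble put $E_j=\beta\im-\alpha\dot c_j$, which is bounded away from zero. For $j\neq k$ let $d_{jk}=\operatorname{dist}(c_j,c_k)$. Then $\operatorname{dist}(D_j,D_k)\geq d_{jk}/C$, every time derivative of $c_j-c_k$ is bounded by $Cd_{jk}$, and
\begin{equation}\label{sums}
\sum_{k\neq j}(\eps/d_{jk})^2\leq C|\log\eps|,\qquad \sum_{k\neq j}(\eps/d_{jk})^p\leq C_p\quad(p>2).
\end{equation}
In particular, time derivatives along the bubbles do not worsen the kernel bounds below. In this section constants may depend on $n$.

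\begin{lemma}\label{first}
For $R=R^0$ we have $W(Z_j)-\dot c_j=O(\eps^{1/5})$ on all bubbles. In particular $\FF(R^0)=O(\eps^{1/5})$.
\end{lemma}

\begin{proof}
Let $\phi=G*\sum_{k\in\BB}\one_{D_k}$ and $\breve\phi=G*s$. We claim that, for $j\in\BB$, $\xi\in(1+3\delta)B_j^0$ and $l=1,2$,
\begin{equation}\label{twoscale}
\nabla^l\phi(c_j+\eps\xi)=\nabla^l\breve\phi(c_j)+\eps^{2-l}\nabla^l\Phi_j(\xi)+O(\eps^{1/5}),
\end{equation}
where the error is bounded together with all its derivatives in $(t,\xi)$.

Let $h=\eps^{-1/5}$ and $\ell=\eps h$, and let $\rho$ be a radial mollifier supported in the unit disc. By the mean value property, $G=G*\rho_\ell+\Gamma(\cdot/\ell)$ up to a constant. Here $\Gamma=\frac1{2\pi}(\log|\cdot|-\rho*\log|\cdot|)$ is supported in the unit disc.

For the first part we use $|\nabla^{p}G*\rho_\ell(x)|\leq C_p(|x|+\ell)^{-p}$, $p\ge1$. Compare the integral of $\nabla^lG*\rho_\ell(c_j+\eps\xi-\cdot)$ over $D_k$ with the integral of $\nabla^lG*\rho_\ell(c_j-X(t,y))\,s(0,y)$ over the square of side $\eps$ at $\eps k$. They differ by $O(\eps^3(d_{jk}+\ell)^{-3})$, and these errors sum to $O(1/h)$. Since $\breve\phi*\rho_\ell=\breve\phi+O(\ell^2)$, this part gives the first term of \eqref{twoscale}.

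The second part equals
\[
\eps^2\sum_k\int_{B_k^0}\Gamma\Big(\frac{\xi-\xi'-(c_k-c_j)/\eps}{h}\Big)\dif\xi',
\]
and only the terms with $|k-j|\leq Ch$ contribute. For $k\neq j$, replace $B_k^0$ by $B_j^0$ and $(c_k-c_j)/\eps$ by $\nabla X(t,\eps j)(k-j)$. These changes are $O(\eps h^2)$ and take place away from the singularity. So the $\xi$-gradient of the sum changes by $O(\eps h^4)$. The new sum is $\Phi_j-\Phi_j*\rho_h$, and $\nabla\Phi_j*\rho_h=O(1/h)$ by Fourier series. This proves \eqref{twoscale}.

The satellites contribute $O(\eps)$ to $Y$ and $\nabla Y$ on every bubble, except that satellite $i$ adds $M_i$ to $\nabla Y$ on itself. By the choice of $M_i$, on $D_j$ and on all its satellites we get
\[
\nabla Y=(\nabla^2\breve\phi+(1-s)M)(t,c_j)+O(\eps^{1/5}).
\]
Also $\frac{\mathrm d}{\mathrm dt}\sum_k\int_{D_k}x\dif x=\int sV+O(\eps)$. By \eqref{uW}, $\breve W=\PP\nabla\breve\phi-\alpha\int sV-\beta(1-\int s)\im$. Hence \eqref{chain} gives, on these bubbles,
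\[
W(Z)=(\breve W+(1-s)ME)(t,c_j)+O(\eps^{1/5}).
\]
By Lemma~\ref{disc}, the main term is $V(t,c_j)=\dot c_j$. Finally, $\dot c_i=\dot c_j+O(\eps)$.
\end{proof}

\subsection{Proof of (H1)}
Let $f$ have zero mean. When $R$ varies in the direction $f$, the variation of $\one_D$ is $\mu=\sum_k\mu_k$, where $\mu_k$ is the push-forward of $r_k^2f_k\dif\omega$ by $Z_k$. The variation of $Y$ is
\[
Y_f(x)=\int(\nabla G(x-x')-x')\dif\mu(x').
\]
The expression $(W-\dot c_j)\wedge\partial_\omega\zeta_j$ is the $\omega$-derivative of a stream function evaluated on the curve. Therefore
\begin{equation}\label{L}
(Lf)_j=r_j\partial_tf_j+\partial_\omega(a_jf_j)-(\PP Y_f)(Z_j)\wedge\partial_\omega\zeta_j,\qquad
a_j=\frac{\zeta_j\wedge(W(Z_j)-\dot c_j)}{2R_j}.
\end{equation}
On slowly varying $f$ this is close to a static operator. For $R=R^0$ let
\[
\varphi_j(\xi)=r_j^{-2}\sum_{k\in\BB\cup\{j\}}(G*\mu_k)(c_j+r_j\xi),\qquad
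(L^0f)_j=-\nabla(E_j\cdot\nabla\varphi_j)(\zeta_j^0)\wedge\partial_\omega\zeta_j^0 .
\]

\begin{lemma}\label{slow}
Let $R-R^0=O(\lambda)$ have zero mean, where $\eps^{1/5}\leq\lambda\leq\eps^{1/10}$. Then $W(Z_j)-\dot c_j$ and $a_j$ are $O(\lambda)$. If $f=O(1)$, then $Lf=L^0f+O(\lambda)$. Each of these bounds uses only finitely many derivatives of $R$ and $f$.
\end{lemma}

\begin{proof}
The measure $\mu_k$ has zero mass. For $k\neq j$, its contribution to $\nabla^lY_f(Z_j)$ is thus $O(r_k^3d_{jk}^{-2-l})$. By scaling, the contribution of $\mu_j$ is $O(r_j^{1-l})$. By \eqref{sums},
\[
Y_f(Z_j)=O(\eps|\log\eps|),\qquad \nabla Y_f(Z_j)=O(1),
\]
and the satellites $k\neq j$ contribute $O(\eps^3)$ to the second quantity. In the same way $r_j\nabla Y(Z_j)=O(\eps|\log\eps|)$ and $r_j\nabla^2Y(Z_j)=O(1)$. So, by \eqref{chain}, the derivative of $W(Z_j)$ in the direction $f$ is $O(1)$. Integrating from $R^0$ to $R$ and using Lemma~\ref{first} gives the first claim.

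Replacing $R$ by $R^0$ changes each of the above contributions by $O(\lambda)$ times its bound. Apply \eqref{chain} to $Y_f$, and use $\beta\im-\alpha\partial_tZ_j=E_j+O(\eps)$. Then \eqref{L} gives the second claim.
\end{proof}

\begin{lemma}\label{static}
If $y=O(1)$ has zero mean, there is $f=O(1)$ with zero mean such that $L^0f=y$.
\end{lemma}

\begin{proof}
Solve a Neumann problem in $B_j^0$ and take a complex primitive. This gives a harmonic function $v_j$, bounded with all derivatives, such that $-\nabla(E_j\cdot\nabla v_j)\wedge\partial_\omega\zeta^0_j=y_j$. It suffices to achieve $\varphi_j=v_j$ on $\partial B_j^0$ modulo affine functions.

Consider first $j\in\BB$. Then $\varphi_j(\zeta_j^0)=(Sf)_j=\sum_{k\in\BB}\int G(Z_j-Z_k(\omega'))f_k\dif\omega'$. Let $\Pi_j$ be the $L^2(\Sp)$ projection onto the orthogonal complement of the traces of affine functions. Set
\[
\widetilde S=-\Pi S\Pi+(\mathrm{Id}-\Pi).
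\]
For $f$ with zero mean, $-\langle Sf,f\rangle=\eps^{-4}\|\nabla G*\mu\|_2^2$. Any function in $H^{1/2}(\Sp)$ extends from $\partial D_j$ to $H^1_0(\Omega_j)$ with uniformly bounded Dirichlet norm. By duality, $\langle\widetilde Sf,f\rangle\geq C^{-1}\sum_j\|f_j\|_{H^{-1/2}}^2$.

The projections remove the affine part of the kernel in both variables. So the off-diagonal blocks of $\widetilde S$ have kernels $O((\eps/d_{jk})^4)$. The diagonal blocks are $\frac12|\partial_\omega|^{-1}$ plus kernels $O(1)$.

We pass from $\ell^2$ to $\ell^\infty$ with the usual weights. Fix $j_0$ and put $w_j=(1+\kappa d_{jj_0}/\eps)^{-3/2}$. Then $|w_j/w_k-1|\leq C\kappa(d_{jk}/\eps)^{3/2}$. By Schur's test and \eqref{sums} with $p=\frac52$, the operator $w\widetilde Sw^{-1}$ is still coercive for a small fixed $\kappa$. Since $w$ is bounded in $\ell^2$,
\[
\sup_j\|f_j\|_{H^{-1/2}}\leq C\sup_j\|(\widetilde Sf)_j\|_{H^{1/2}} .
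\]
The form of the blocks gives the corresponding bounds for all $\omega$-derivatives. Differentiating the equation gives them for $t$-derivatives. So $f=-\widetilde S^{-1}\Pi v$ is $O(1)$. It satisfies $\Pi f=f$ and $\Pi Sf=\Pi v$, as required.

For a satellite $j$, the part of $\varphi_j$ due to the large bubbles is now known, and its Hessian is $O(1)$. Subtract it from $v_j$ and apply the same argument to this bubble alone.
\end{proof}

Start from $R^0$, and repeatedly replace $R$ by $R+f$, where $L^0f=-\FF(R)$. By Lemmas~\ref{first}, \ref{slow} and~\ref{static}, after $l$ steps we have $R=R^0+O(\eps^{1/5})$ and $\FF(R)=O(\eps^{(l+1)/5})$. The last assertion of (H1) follows from Lemma~\ref{slow} and the maximum principle. \qed

\section{The linearized equation}\label{sec:linear}

We prove (H2). Let $R$ be admissible. In this section $C$ is independent of $n$ and $\eps$, while $C_n$ may depend on $n$. The symbol $o(1)$ refers to $\eps\to0$ with all other parameters fixed. We take $k_0$ so large that $a_j=o(1)$ in $C^{10}$ (Lemma~\ref{slow}), and that the regular kernels below are bounded in $C^{10}$.

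We regard $g_j$ modulo functions of $t$. We write $|\cdot|_\sigma$ for the norm of $H^\sigma(\Sp)/\R$, and $\|\cdot\|_\sigma$ for its $L^2$ norm in time. \emph{In this section error terms are measured in $L^2$ in all their variables, and in $\ell^2$ over $j$.}

\subsection{The adjoint}
Extend $g_j$ harmonically to $D_j$. Define $U_k=U_k[g]$, locally and up to a function of $t$, by $\nabla U_k=\Q(\one_{D_k}\nabla g_k)$. Put $U=\sum_kU_k$ and $U^\BB=\sum_{k\in\BB}U_k$. We claim that
\begin{equation}\label{adj}
\sum_jr_j\iint(Lf)_jg_j=-\sum_jr_j^2\iint f_j(L'g)_j,\qquad
(L'g)_j=\partial_tg_j+\frac{a_j}{r_j}\partial_\omega g_j+(\PP U)^{\rm out}(Z_j).
\end{equation}
By the divergence theorem, the last term of \eqref{L} contributes $-\iint_D\PP Y_f\cdot\nabla g$. Move $\mu$ slightly outside $\bar D$; this changes $\PP Y_f|_D$ as little as we wish. Since $\int_D(\nabla G(x-x')-x')\cdot\nabla g\dif x=-U(x')$ and $\PP^*=-\PP$, the contribution equals $-\iint\PP U\dif\mu\dif t$. Letting $\mu$ return to $\partial D$ gives \eqref{adj}. Thus $L^*$ and $L'$ differ only by a sign and by powers of $r_j$.

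Let $L_j'g_j$ be given by the formula for $(L'g)_j$ with $U_j$ in place of $U$. Let $\TT g=(U(Z_j))_j$ and $\TT_jg_j=U_j(Z_j)$. As in \eqref{chain},
\begin{equation}\label{self}
r_jL_j'g_j=r_j\partial_t\big((1+\alpha\TT_j)g_j\big)+a_j\partial_\omega g_j+(\beta\im-\alpha\partial_tZ_j)\cdot r_j\nabla U_j^{\rm out}.
\end{equation}
Outside $D_k$, the function $U_k$ is a double layer potential:
\begin{equation}\label{double}
\nabla U_k(x)=\int_{\partial D_k}g_k(x')\,(\nabla^2G(x-x')+\mathrm{Id})\,\nu(x')\dif S(x').
\end{equation}
Let $\tau=\im\nu$. Modulo operators with regular kernels, the classical jump relations give
\begin{equation}\label{symbols}
\TT_j=\tfrac12,\qquad r_j\nabla U_j^{\rm out}=\frac{\tau\,\partial_\omega g_j-\nu\,|\partial_\omega|g_j}{2|\partial_\omega\zeta_j|}.
\end{equation}
Differentiating \eqref{double} gives $\PP U_k[g]=\alpha U_k[\partial_tg]+\mathcal E_k$. At distance $d\geq r_k/C$ from $D_k$ we have
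\begin{equation}\label{decay}
|\nabla^{1+l}U_k[g]|\leq Cr_kd^{-2-l}|g_k|_{-1},\qquad
|\nabla^{1+l}\mathcal E_k|\leq Cr_kd^{-3-l}|g_k|_{0}.
\end{equation}
The first bound improves by a factor $r_k/d$ if $\int_{D_k}\nabla g_k=0$.

\subsection{Interaction between the bubbles}
Set
\[
F=\|L'g\|_0,\qquad \NN=\|(g_j/r_j)_j\|_0+F .
\]
Our aim is to show that $\NN\leq C_nF/\eps$.

\begin{lemma}\label{inter}
For small $\eps$ the following holds.
\begin{enumerate}[(a)]
\item $|v|_{-1}\leq C|(1+\alpha\TT)v|_{-1}$ at each time. The same is true for each $\TT_j$.
\item $\sum_{j\in\BB}\big(\|L_j'g_j\|_0^2+\int_I\int_{\mathcal A_j}|\nabla\PP U^\BB|^2\big)\leq C\NN^2$.
\item For $i\in\Sat$ let $\eta_i(t)=\eps\nabla\PP U^\BB(t,c_i)$. Then $\|\eta\|_{L^2}\leq C_n\NN$ and
\[
L_i'g_i=(L'g)_i-\eps\,\eta_i\cdot\zeta_i^0+o(\eps)\NN .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{CZ}
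\sum_{j\in\BB}\|\nabla(U^\BB-U_j)[v]\|_{L^2(\Omega_j)}^2\leq C|v|_{-1}^2 .
\end{equation}
Split $v_k$ into a linear function and a remainder whose gradient has zero integral over $D_k$. The linear part has Dirichlet norm at most $C|v_k|_{-1}$. For it, \eqref{CZ} holds because $\Q$ is bounded on $L^2$. For the remainder, the improved bound \eqref{decay} gives the matrix $(\eps/d_{jk})^3$, and Schur's test applies.

(a) Blocks of $\TT$ with $j\neq k$ that involve a satellite are bounded by $C_n\eps^3d_{jk}^{-2}$. Together they have norm $o(1)$, by \eqref{sums}. With \eqref{symbols} and \eqref{CZ}, this gives $|(\TT-\frac12)v|_{1/2}\leq C|v|_{-1}$.

For the Dirichlet product on $D$, which is equivalent to that of $H^{1/2}$, the operator $\TT$ is the compression of $\Q$. So it is symmetric with $0\leq\TT\leq1$. Since $\alpha>-1$, the operator $1+\alpha\TT$ is uniformly invertible on $H^{1/2}$. Now (a) follows from
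\[
(1+\tfrac\alpha2)(1+\alpha\TT)^{-1}=1-\alpha(1+\alpha\TT)^{-1}(\TT-\tfrac12).
\]
The same proof applies to a single bubble.

(b), (c) By \eqref{self}, \eqref{symbols}, \eqref{decay} and Schur's test, $\|L'g-(1+\alpha\TT)\partial_tg\|_{-1}\leq C\NN$. Hence $\|\partial_tg\|_{-1}\leq C\NN$ by (a). Apply \eqref{CZ} to $\partial_tg$, and use \eqref{decay} for the terms $\mathcal E_k$ and for $U_j$ on $\mathcal A_j$. We obtain
\[
\sum_{j\in\BB}\int_I\Big(\int_{\Omega_j}|\nabla\PP(U^\BB-U_j)|^2+\int_{\mathcal A_j}|\nabla\PP U^\BB|^2\Big)\leq C\NN^2 .
\]
By \eqref{decay} and \eqref{sums}, the satellites $k\neq j$ contribute at most $C_nr_j|\log\eps|\,\NN$ to $(L'g)_j$. This is $o(1)\NN$ on $\BB$ and $o(\eps)\NN$ on $\Sat$. Interior estimates for harmonic functions now give (b). Together with a Taylor expansion of $\PP U^\BB$ at $c_i$, they give (c).
\end{proof}

\subsection{One bubble}
Here we drop the index $j$ and write
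\[
\mathsf G=\|g\|_{1/2}+r\|\partial_tg\|_{-1/2}.
\]
The next lemma is the place where convexity is essential.

\begin{lemma}[Subelliptic estimate]\label{sub}
For every bubble, $\mathsf G\leq C(r\|L'_jg\|_0+\|g\|_0)$.
\end{lemma}

\begin{proof}
Let $\mathsf N=r\|L_j'g\|_0+\|g\|_0$, and take $g$ with zero mean. By \eqref{self} and Lemma~\ref{inter}(a), $r\|\partial_tg\|_{-1}\leq C\mathsf N$. So the terms of \eqref{self} with regular kernels are bounded by $C\mathsf N$ in $L^2$. By \eqref{symbols}, $\|(\mathsf X-\mathsf S)g\|_{L^2}\leq C\mathsf N$, where
\[
\mathsf X=r\partial_t+\gamma\partial_\omega+\tfrac12\partial_\omega\gamma,\qquad
\mathsf S=|\partial_\omega|^{1/2}\sigma|\partial_\omega|^{1/2},
\]
and, up to $o(1)$ in $C^{1}$,
\[
\gamma=\frac{E\cdot\tau}{(2+\alpha)|\partial_\omega\zeta|},\qquad
\sigma=\frac{E\cdot\nu}{(2+\alpha)|\partial_\omega\zeta|}.
\]
The operator $\mathsf X$ is skew and $\mathsf S$ is symmetric, so
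\[
\|(\mathsf X-\mathsf S)g\|^2=\|\mathsf Xg\|^2+\|\mathsf Sg\|^2+\langle[\mathsf X,\mathsf S]g,g\rangle .
\]
Modulo bounded operators, $[\mathsf X,\mathsf S]=|\partial_\omega|^{1/2}\varpi|\partial_\omega|^{1/2}$, where $\varpi=r\partial_t\sigma+\gamma\partial_\omega\sigma-\sigma\partial_\omega\gamma$.

Let $\varkappa>0$ be the curvature, so that $\partial_\omega\nu=\varkappa|\partial_\omega\zeta|\tau$. At the two points where $E\cdot\nu=0$,
\[
\varpi=\frac{\varkappa|E|^2}{(2+\alpha)^2|\partial_\omega\zeta|}+o(1).
\]
By compactness, $\varpi+C\sigma^2\geq1/C$ everywhere. Moreover,
\[
\iint\sigma^2\big||\partial_\omega|^{1/2}g\big|^2\le\langle\mathsf Sg,\sigma g\rangle+C\|g\|^2\leq C\|\mathsf Sg\|\|g\|+C\|g\|^2 .
\]
Combining these facts and absorbing $\|\mathsf Sg\|$ gives $\|g\|_{1/2}\leq C\mathsf N$. The equation then bounds $r\|\partial_tg\|_{-1/2}$.
\end{proof}

It remains to control the low modes. For a harmonic polynomial $p$ define the moment
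\[
\mom(p)=\int_{\partial B^0}g\,\partial_\nu p\dif S=\int_{B^0}\nabla g\cdot\nabla p\dif\xi ,
\]
where $g$ is placed on $\partial B^0$ by means of $\zeta^0$ and extended harmonically.

For a satellite, let $U^0$ and $\TT^0$ be the analogues of $U_j$ and $\TT_j$ for the ellipse $B^0$ in the whole plane. In elliptic coordinates $(\varrho,\varsigma)$, the harmonic polynomials $\cosh l\varrho\cos l\varsigma$ and $\sinh l\varrho\sin l\varsigma$ are eigenfunctions of $\TT^0$, with eigenvalues in $(0,1)$. For a disc, $\TT^0=\frac12$. We set
\[
\MM=\alpha+(\TT^0)^{-1}\ \text{ for satellites},\qquad \MM=\alpha\ \text{ for large bubbles}.
\]
In both cases $\MM$ acts on harmonic polynomials of degree at most $l$ modulo constants, and it is smooth in $t$. It is either invertible or identically zero.

\begin{lemma}[Moments]\label{moments}
For every $\kappa>0$ there are $K$ and $C_\kappa$, independent of $n$ and $\eps$, with the following property. Suppose that
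\begin{equation}\label{tri}
r\frac{\mathrm d}{\mathrm dt}\big(\mom(\MM p)+e_p\big)=\mom(E\cdot\nabla p)+e_p'
\end{equation}
for $p=\Re\xi^l,\Im\xi^l$ and $1\leq l\leq K$, where $e_p$ has compact support in time. Then
\[
\|g\|_0\leq\kappa\,\mathsf G+C_\kappa\mathsf e,\qquad \mathsf e=r\|g\|_0+\sum_p\big(\|e_p\|_{L^2}+\|e_p'\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Let $\mom_l$ and $\mathsf n_l$ be the vectors formed by $\mom(p)$ and by $\mom(\MM p)+e_p$, for the listed $p$ of degree at most $l$. Put $\mom_0=0$.

Harmonic polynomials are dense among the harmonic $H^1$ functions of a convex domain. So $g$ is constant if all its moments vanish. The embedding $H^{1/2}\subset L^2$ and the family of shapes are compact. Hence there is $K$ such that $|g|_0\leq\frac\kappa2|g|_{1/2}+C_\kappa|\mom_{K-1}|$.

Since $E\neq0$, the operator $E\cdot\nabla$ maps harmonic polynomials of degree at most $l+1$ onto those of degree at most $l$. So \eqref{tri} gives smooth matrices $P_l(t)$ with
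\[
\|\mom_l-rP_l\dot{\mathsf n}_{l+1}\|\leq C\mathsf e,\qquad r\|\dot{\mathsf n}_l\|\leq C(\|\mom_{l-1}\|+\mathsf e).
\]
If $\MM$ is invertible, then $\|\mom_l-P_l'\mathsf n_l\|\leq C\mathsf e$ for a smooth matrix $P_l'$. Pair the first relation with $P_l'\mathsf n_l$ and integrate by parts in time. This gives
\[
\|\mom_l\|^2\leq C(\mathsf G+\mathsf e)(\|\mom_{l-1}\|+\mathsf e).
\]
If $\MM=0$, we pair with $\mom_l$ instead. The same bound follows from $\|\mathsf n_{l+1}\|\leq\mathsf e$ and $r\|\dot\mom_l\|\leq C\mathsf G$.

By induction on $l$ and Young's inequality, $\|\mom_l\|\leq\kappa'\mathsf G+C_{l,\kappa'}\mathsf e$ for every $\kappa'>0$ and $l<K$. Taking $\kappa'$ small concludes the proof.
\end{proof}

\subsection{Proof of (H2)}
\textit{Step 1. The satellites are determined by their own equations.} Let $i\in\Sat$. For a harmonic polynomial $p$, let $\varphi_p$ be the continuous function which equals $p$ in $B^0$ and is bounded and harmonic outside. Then $\mu_p=\Delta\varphi_p$ is a smooth density on $\partial B^0$ with zero mass. Up to a constant, $\varphi_p=U^0[(\TT^0)^{-1}p]$. Green's identity, used as in \eqref{adj}, gives
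\[
\int g\dif\mu_p=-\mom((\TT^0)^{-1}p),\qquad
\int\TT^0g\dif\mu_p=-\mom(p),\qquad
\int E\cdot(\nabla U^0)^{\rm out}\dif\mu_p=\mom(E\cdot\nabla p).
\]
Integrate \eqref{self} against $\mu_p$. Replacing the actual operators by those of the ellipse, and dropping $a_i$ and $r\partial_t\mu_p$, costs $o(1)\|g_i\|_0$. We obtain \eqref{tri} with
\begin{equation}\label{sattri}
e_p=o(1)\|g_i\|_0,\qquad e_p'=-r_i\int L_i'g_i\dif\mu_p+o(1)\|g_i\|_0 .
\end{equation}
Lemma~\ref{moments} with small $\kappa$ and Lemma~\ref{sub} give $\mathsf G_i\leq Cr_i\|L_i'g_i\|_0$. By Lemma~\ref{inter}(c),
\begin{equation}\label{satsmall}
\Big(\sum_{i\in\Sat}r_i^{-2}\mathsf G_i^2\Big)^{1/2}\leq C_n(\eps\NN+F).
\end{equation}

\textit{Step 2. The satellites measure $\nabla\PP U^\BB$.} Take $p$ linear in \eqref{tri} and \eqref{sattri}, so that $\mom(E\cdot\nabla p)=0$. Insert Lemma~\ref{inter}(c). The pairing
\[
\int\eta\cdot\zeta^0\dif\mu_p=-\int_{B^0}\eta\cdot\nabla(\TT^0)^{-1}p\dif\xi
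\]
between vectors $\eta$ and linear functions $p$ is non-degenerate and smooth in $t$. So we can solve for $\eta_i$ after dividing by $\eps r_i$. By \eqref{satsmall},
\begin{equation}\label{obs}
\eta_i=\eps\,\dot e_i+e_i',\qquad \|e\|_{L^2}+\|e'\|_{L^2}\leq o(1)\NN+C_nF/\eps ,
\end{equation}
where each $e_i$ has compact support in time.

\textit{Step 3. The large bubbles.} Let $j\in\BB$. The centers of its satellites lie on the curve $\mathcal C_j=c_j+\eps(1+\delta)\partial B_j^0\subset\mathcal A_j$. Let $p_j=p((x-c_j)/\eps)$, and let $\tilde p_j$ be its harmonic conjugate. For $\psi$ harmonic in $\mathcal A_j$ put
\[
\mathcal I_p(\psi)=\int_{\mathcal C_j}(\psi\,\partial_\nu p_j-p_j\partial_\nu\psi)\dif S
=-\int_{\mathcal C_j}(\tilde p_j\partial_\tau\psi+p_j\partial_\nu\psi)\dif S .
\]
Inside $\mathcal C_j$ we have $\Delta U^\BB=\nabla\cdot(\one_{D_j}\nabla g_j)$. Also $\eps\PP p_j=(E_j\cdot\nabla p)_j$. Green's identity gives the exact formula
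\[
\eps\,\mathcal I_p(\PP U^\BB)=\alpha\eps\frac{\mathrm d}{\mathrm dt}\int_{D_j}\nabla g_j\cdot\nabla p_j-\int_{D_j}\nabla g_j\cdot\nabla(E_j\cdot\nabla p)_j .
\]
The two integrals equal $\mom(p)$ and $\mom(E_j\cdot\nabla p)$, up to $o(1)\|g_j\|_0$.

Approximate $\mathcal I_p$ by its Riemann sum in $\omega$ at the $n$ satellites. By interior estimates in $\mathcal A_j$ and Lemma~\ref{inter}(b), the error is at most $C_p\NN/n$, with $C_p$ independent of $n$. The Riemann sum is a linear combination of the vectors $\eta_i$, with coefficients that are uniformly smooth in $t$. Inserting \eqref{obs}, we obtain \eqref{tri} with $\MM=\alpha$ and
\[
\eps^{-1}\Big(\sum_{j\in\BB}\mathsf e_j^2\Big)^{1/2}\leq\Big(\frac{C_K}{n}+o(1)\Big)\NN+C_{K,n}\frac F\eps .
\]
By Lemmas~\ref{sub} and~\ref{inter}(b),
\begin{equation}\label{bigG}
\eps^{-1}\Big(\sum_{j\in\BB}\mathsf G_j^2\Big)^{1/2}\leq C\NN .
\end{equation}
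Apply Lemma~\ref{moments} to the large bubbles and add \eqref{satsmall}. The result is
\[
\NN\leq\Big(C\kappa+\frac{C_\kappa}{n}+o(1)\Big)\NN+C_{\kappa,n}\frac F\eps .
\]
We choose first $\kappa$ small, then $n$ large, and finally $\eps$ small. This gives $\NN\leq C_nF/\eps$.

By \eqref{satsmall} and \eqref{bigG}, $\|g\|_{1/2}+\|\partial_tg\|_{-1/2}\leq C_nF/\eps$. By Plancherel's identity, the left-hand side controls $\|g\|_{H^{1/2}(\R\times\Sp)}$. In view of \eqref{adj}, this is (H2), and the proof of Theorem~\ref{HP} is complete. \qed

\end{document}
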